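\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}

\title[Subvarieties homologous to Schubert varieties]{The subvarieties homologous to a Schubert variety in rational homogeneous spaces}
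\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_0$ be a Schubert variety, possibly singular, in a rational homogeneous space $X=G/P$, where $G$ is of type $ADE$ or $X$ is Hermitian symmetric. We determine all subvarieties of $X$ homologous to $X_0$. Such a subvariety is determined by a tuple of Chow forms, which are vectors in fundamental representations of $G$. A tuple occurs if and only if the moment polytope of its orbit closure lies in a cone read off from the weights of the open cell of $X_0$, and the subvariety is then given by an explicit formula. The condition is equivalent to a system of equations indexed by pairs of roots. The statements and proofs are uniform in $G$, $P$ and $X_0$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the family of \emph{all} subvarieties of a rational homogeneous space that have the homology class of a given Schubert variety. Let $X=G/P$, where $G$ is a simply connected complex semisimple group and $P$ is a parabolic subgroup containing a Borel subgroup $B$. The classes of the Schubert varieties, that is, of the $B$-orbit closures, form a basis of $H_*(X,\mathbb Z)$ in which effective cycles have nonnegative coordinates. An effective cycle homologous to a Schubert variety $X_0$ is therefore an irreducible reduced subvariety. We call it a \emph{representative} of $[X_0]$. If every representative is a translate of $X_0$ under $\operatorname{Aut}_0(X)$, then $X_0$ is \emph{homologically rigid}. This often fails. For instance, the Schubert divisor in $\Gr(2,4)$ is a quadric cone, and it is homologous to a smooth quadric.

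The study of representatives goes back to the smoothing question of Borel and Haefliger \cite{BH61}. Bryant \cite{Bry00} described the cycles representing the multiples of several Schubert classes in Hermitian symmetric spaces. Rigidity criteria and constructions of nontrivial representatives were given for Grassmannians and Hermitian symmetric spaces in \cite{Cos11, RT12, CR13}, and for flag varieties of classical type in \cite{Cos14, LSY24}. For smooth Schubert varieties one has the following result, due to Hong and Mok in Picard number one and to Ding and Li in general.

\begin{theorem}[\cite{HM13}, Theorem 1.2 in \cite{DL26}]\label{thm-known}
If all marked roots of $X=G/P$ are long, in particular if $G$ is of type $ADE$, then every smooth Schubert variety in $X$ is homologically rigid.
\end{theorem}

Behind these results lies the problem, recalled at the beginning of \cite{DL26}, of describing all the representatives, whether or not the class is rigid. We solve it for every Schubert class in types $ADE$ and in Hermitian symmetric spaces.

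We need some notation. Fix a maximal torus $T\subset B$, with positive roots $\Phi^+$, simple roots $R$, root vectors $e_\delta$ and Weyl group $W$. The preimage of $X_0$ in $G/B$ is $X(w)=\overline{BwB/B}$ for a unique $w\in W$. Put
\[
\Phi_w=\{\delta\in\Phi^+\mid w^{-1}\delta<0\},\qquad \Psi_w=\Phi^+\setminus\Phi_w,\qquad K_w=\sum_{\eta\in\Phi_w}\mathbb R_{\geq0}\,\eta .
\]
Thus $K_w$ is the cone spanned by the weights of the open cell of $X(w)$. Let $V(\mu)$ be the irreducible $G$-module of highest weight $\mu$, let $V_\alpha=V(\omega_\alpha)$ be the fundamental modules, and set
\[
D=R\cap\Psi_w,\qquad Y=\prod_{\alpha\in D}\PP(V_\alpha).
\]
The representatives of $[X_0]$ are the points of a reduced projective subscheme $\sH$ of the Hilbert scheme. Each representative $Z$ has a tuple of \emph{Chow forms} $c(Z)\in Y$, see Section \ref{s-chow}. For a linear subspace of a projective space this is its Pl\"ucker vector.

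\begin{definition}
A \emph{covariant} is a $G$-equivariant polynomial map $\bigoplus_{\alpha\in D}V_\alpha\to V(\mu)$ which is homogeneous of some degree $n_\alpha$ in each $V_\alpha$. Its \emph{defect} is $\sum n_\alpha\omega_\alpha-\mu$. A point $y\in Y$ is \emph{admissible} if every covariant whose defect is not in $K_w$ vanishes at $y$.
\end{definition}

Let $v_\alpha\in V_\alpha$ be a highest weight vector. Let $v_\alpha^*$ be the linear form which is $1$ on $v_\alpha$ and $0$ on the other weight spaces. On the open set $Y^\circ\subset Y$ where no $v_\alpha^*$ vanishes, we always normalize $y=(y_\alpha)$ by $\langle v_\alpha^*,y_\alpha\rangle=1$. Define
\[
\Sigma=\Big\{y\in Y^\circ\ \Big|\ \sum_{\alpha\in D}\langle v_\alpha^*,e_\delta y_\alpha\rangle=0\ \text{ for all }\delta\in\Phi^+\Big\}.
\]
Our main result is the following.

\begin{theorem}\label{thm-main}
Assume that all simple factors of $G$ are of type $ADE$, or that $G$ is simple and $P$ is cominuscule. Let $X_0\subset X=G/P$ be any Schubert variety.
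\begin{enumerate}
\item The map $c:\sH\to Y$ is a $G$-equivariant closed embedding, and its image is the set of admissible points.
\item The representative with Chow forms $y$ is
\[
Z_y=\overline{\{\,gwP\mid g\in G,\ g^{-1}y\in\Sigma\,\}}\subset G/P .
\]
\end{enumerate}
\end{theorem}

Here $P$ is called cominuscule if its unipotent radical is abelian; this case covers all irreducible compact Hermitian symmetric spaces. No assumption is made on the singularities of $X_0$ or on the Picard number of $X$.

The covariants of nonzero defect cut out the closed $G$-orbit in $Y$, which parametrizes the translates of $X_0$. They are the generalized Pl\"ucker and incidence relations. Theorem \ref{thm-main} says exactly which of these relations are forced by the homology class. For example, let $G=\mathrm{SL}_4$ and $D=\{\alpha_2\}$. The Pl\"ucker quadric has defect $\alpha_1+2\alpha_2+\alpha_3$, which lies in $K_w$ only when $X(w)$ is a divisor.

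Admissibility can be tested on a finite list of equations and their translates.

\begin{theorem}\label{thm-equations}
Let $G$ and $w$ be arbitrary, and let $\lambda=\sum_{\alpha\in D}\omega_\alpha$. For $y\in Y$ the following are equivalent.
\begin{enumerate}
\item[(i)] The point $y$ is admissible.
\item[(ii)] The moment polytope of $\overline{Gy}$, for the Segre polarization, is contained in $\lambda-K_w$.
\item[(iii)] For all $\beta\in\Psi_w$ and $\delta\in\Phi^+$ with $\beta+\delta\notin K_w$, one has
\[
\sum_{\alpha\in D}\langle v_\alpha^*,e_\beta e_\delta z_\alpha\rangle=0\qquad\text{for all }z\in Gy\cap\Sigma .
\]
\end{enumerate}
\end{theorem}

We give two applications. The first shows that the homology class controls the position of the tangent spaces of a representative.

\begin{corollary}\label{cor-distribution}
In the setting of Theorem \ref{thm-main}, let $Z$ be a representative of $[X_0]$ and let $\sD\subset TX$ be a $G$-invariant subbundle. Then $TZ\cap\sD$ and $TX_0\cap\sD$ have the same generic rank. In particular, if $X_0$ is tangent to $\sD$, then so is $Z$.
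\end{corollary}

The second determines $\sH$ for two classes in adjoint varieties. We number the simple roots as in Bourbaki, and write $w_0$ for the longest element of $W$.

\begin{corollary}\label{cor-examples}
Let $X$ be the adjoint variety of $G$, and let $(G,w,H)$ be one of
\[
(D_4,\ s_1s_3s_4s_2w_0,\ G_2),\qquad (E_6,\ s_1s_6s_3s_5s_4s_2w_0,\ F_4).
\]
Then $\sH$ is smooth and irreducible, of dimension $14$ and $26$ respectively. It has a dense $G$-orbit, consisting of the translates of a closed $H$-orbit in $X$. In particular $X_0$ is singular and homologous to a smooth subvariety.
\end{corollary}

\begin{remark}
The construction of $Z_y$ works for every $G$, but without some hypothesis it does not give all representatives. For a line in $\PP^3$, viewed as a homogeneous space of $\mathrm{Sp}_4$, one has $\sH=\Gr(2,4)$ and $Y=\PP^4$, so $c$ is not an embedding. The hypothesis of Theorem \ref{thm-main} enters only through Lemma \ref{lem-roots}. We do not treat the multiples $r[X_0]$ with $r\geq2$, and we do not decide whether $\sH$ is always smooth.
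\end{remark}

The proof has two halves. First, for admissible $y$ we obtain $Z_y$ from a Bia\l ynicki-Birula cell of $\overline{Gy}$ and compute its class by divided differences. Second, we restrict the normal sheaf of $X(w)$ to the $T$-curves joining the open cell to the Schubert divisors. This shows that the nontrivial first order deformations of $X(w)$ have weights in $-K_w$, which forces admissibility.

Several tools come from the theory of spherical varieties, although $\overline{Gy}$ need not be spherical. The slice $\Sigma$ is that of the local structure theorem of Brion, Luna and Vust \cite{BLV86}. In the spherical case, Bia\l ynicki-Birula cells were related to $B$-orbits by Brion and Luna \cite{BL87}, and the classes of orbit closures were computed with minimal parabolic subgroups by Brion \cite{Bri01}. Normal spaces to highest weight orbits, like the one in Section \ref{s-examples}, are studied in \cite{BCF08}. The relation between homology classes and invariant distributions was investigated by Ressayre \cite{Res17}.

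Section \ref{s-prelim} contains the preliminaries. We construct the representatives in Section \ref{s-construction}, and show in Section \ref{s-deformations} that there are no others (Theorem \ref{thm-main}, Corollary \ref{cor-distribution}). Section \ref{s-equations} contains the proofs of Theorem \ref{thm-equations} and Corollary \ref{cor-examples}.

\section{Preliminaries}\label{s-prelim}

In this section and the next, $G$ and $w$ are arbitrary. We assume $w\neq w_0$, since otherwise there is nothing to prove.

\subsection{Roots and parabolic subgroups}
Let $U\subset B$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup. Lie algebras are denoted by gothic letters and enveloping algebras by $\sU(\cdot)$. The algebra $\fu$ is the vector space direct sum of the subalgebras
\[
\fm=\bigoplus_{\eta\in\Phi_w}\fg_\eta,\qquad \fn=\bigoplus_{\beta\in\Psi_w}\fg_\beta .
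\]
The open cell of $X(w)$ is $\exp(\fm)x_w$, where $x_w=wB$. Since $w^{-1}K_w$ lies in the cone spanned by the negative roots,
\begin{equation}\label{eq-separation}
\text{no nonempty sum of roots from $\Psi_w$ lies in $K_w$.}
\end{equation}
For a $T$-module $M$, let $M_K$ be the sum of its weight spaces with weight in $K_w$.

Let $v=([v_\alpha])_{\alpha\in D}$. It is the only $B$-fixed point of $Y$. The point $v$ and the variety $X(w)$ have the same stabilizer $Q$, namely the parabolic subgroup whose Levi subgroup $L$ has simple roots $R\setminus D$. All positive roots of $L$ lie in $\Phi_w$. Let $U_Q^-$ be the unipotent radical of the parabolic subgroup opposite to $Q$, and put $U_L^-=U^-\cap L$.

\subsection{Divided differences}
For a simple reflection $s$, with simple root $\alpha_s$, let $P_s$ be the minimal parabolic subgroup and let $\pi_s:G/B\to G/P_s$ be the projection. Put $\partial_s=\pi_s^*\pi_{s*}$. Then $\partial_s[X(u)]$ equals $[X(us)]$ if $us>u$, and is zero if $us<u$.

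\begin{lemma}\label{lem-divided}
\begin{enumerate}
\item A homology class of complex dimension less than $\dim G/B$ is determined by its images under all the $\partial_s$.
\item Let $Z$ be a representative of $[X(u)]$. If $us<u$, then $Z$ is a union of fibers of $\pi_s$. If $us>u$, then $\pi_s^{-1}\pi_s(Z)$ is a representative of $[X(us)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u\neq w_0$ choose $s$ with $us>u$. The coefficient of $[X(u)]$ in a class is the coefficient of $[X(us)]$ in its image under $\partial_s$. This proves (1). The class $\partial_s[Z]$ vanishes if $Z$ is a union of fibers, and otherwise it is a positive integer multiple of $[\pi_s^{-1}\pi_s(Z)]$. As Schubert classes are primitive, (2) follows.
\end{proof}

By (2), taking preimages identifies the representatives of $[X_0]$ in $G/P$ with those of $[X(w)]$ in $G/B$. From now on we work in $G/B$.

\subsection{The Hilbert scheme and the Chow forms}\label{s-chow}
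We use the following case of a theorem of Brion.

\begin{theorem}[Theorem 1 in \cite{Bri03}]\label{thm-brion}
Every representative of $[X(w)]$ is normal and admits a flat degeneration in $G/B$ to the reduced Schubert variety $X(w)$.
\end{theorem}

Let $\sH$ be the Hilbert scheme of subschemes of $G/B$ with the Hilbert polynomial and the homology class of $X(w)$, taken with its reduced structure. By Theorem \ref{thm-brion}, every representative is a point of $\sH$. Conversely, a subscheme in $\sH$ contains a representative with the same Hilbert polynomial, so it is equal to it. The only $B$-fixed point of $\sH$ is $o=[X(w)]$. By Borel's fixed point theorem, $o$ lies in every nonempty closed $G$-stable subset of $\sH$.

Let $\alpha\in D$. We have $\Phi_{s_\alpha w_0}=\Phi^+\setminus\{\alpha\}\supset\Phi_w$, so that $s_\alpha w_0=wz_\alpha$ with $\ell(s_\alpha w_0)=\ell(w)+\ell(z_\alpha)$. For $Z\in\sH$ put
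\[
Z^\alpha=\bigcup_{gB\in Z}g\,X(z_\alpha).
\]
This is the result of applying the operations $\pi_s^{-1}\pi_s$ to $Z$ along a reduced word for $z_\alpha$. By Lemma \ref{lem-divided}, it is a divisor of class $[X(s_\alpha w_0)]$. By the Borel--Weil theorem, the effective divisors of this class correspond bijectively to the points $y_\alpha\in\PP(V_\alpha)$, through
\[
H(y_\alpha)=\{gB\mid g^{-1}y_\alpha\text{ has no component of lowest weight}\}.
\]
We define $c(Z)=(y_\alpha)_{\alpha\in D}$ by $Z^\alpha=H(y_\alpha)$.

\begin{lemma}\label{lem-morphism}
The map $c:\sH\to Y$ is a $G$-equivariant morphism, and $c(o)=v$.
\end{lemma}

\begin{proof}
Equivariance is clear, and it implies $c(o)=v$. The divisor $H(y_\alpha)$ is the preimage of the hyperplane $y_\alpha^\perp$ under the equivariant map $\iota:G/B\to\PP(V_\alpha^*)$. These divisors are irreducible and pairwise distinct, so $\iota(H(y_\alpha))$ spans $y_\alpha^\perp$.

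Given $Z\in\sH$, we may thus choose $g_j\in G$ and $x_j\in X(z_\alpha)$ such that the $g_jB$ are smooth points of $Z$ and the $\iota(g_jx_j)$ form a basis of $y_\alpha^\perp$. The preimage of the universal family in $\sH\times G$ is smooth over $\sH$ at $(Z,g_j)$. Hence it has a local holomorphic section $Z'\mapsto g_j(Z')$ through this point. For $Z'$ near $Z$, the hyperplane $c(Z')_\alpha^\perp$ is spanned by the points $\iota(g_j(Z')x_j)$. So $c$ is holomorphic, and it is algebraic because $\sH$ is projective.
\end{proof}

\subsection{The slice}
We regard $Y^\circ$ as a vector space with origin $v$. The group $L$ acts on it linearly. A coordinate on the weight space of $V_\alpha$ of weight $\omega_\alpha-\gamma$ is a linear function on $Y^\circ$ of weight $\gamma$, and here $\gamma$ is a nonempty sum of positive roots. In particular
\[
p_\delta(y)=\sum_{\alpha\in D}\langle v_\alpha^*,e_\delta y_\alpha\rangle\qquad(\delta\in\Phi^+)
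\]
has weight $\delta$. The following is a case of the local structure theorem \cite{BLV86}.

\begin{lemma}\label{lem-slice}
The subspace $\Sigma$ is $L$-stable, and the action map $U_Q^-\times\Sigma\to Y^\circ$ is an isomorphism.
\end{lemma}

\begin{proof}
The form $p_\delta$ is zero if $\delta$ is a root of $L$. The other $p_\delta$ span an $L$-module and satisfy $p_\delta(e_{-\delta}v)\neq0$. Hence $\Sigma$ is an $L$-stable complement to $\fu_Q^-v$, and the differential of the action map at $(1,v)$ is bijective. A regular dominant one-parameter subgroup of $T$ gives positive gradings to the coordinate rings of both sides. A graded homomorphism of positively graded polynomial rings which is bijective on cotangent spaces is an isomorphism.
\end{proof}

For $y\in Y$ put $O_y=\overline{Gy}$ and $S_y=O_y\cap\Sigma$. By Lemma \ref{lem-slice},
\begin{equation}\label{eq-product}
O_y\cap Y^\circ\cong U_Q^-\times S_y .
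\end{equation}
So the scheme $S_y$ is an irreducible reduced $L$-variety containing $v$, and $Gy\cap\Sigma$ is dense in it.

\begin{lemma}\label{lem-weights}
A point $y\in Y$ is admissible if and only if all weights of $T$ in $\C[S_y]$ lie in $K_w$.
\end{lemma}

\begin{proof}
Let $f$ be a covariant of defect $\gamma$ with values in $V(\mu)$. Its highest weight coordinate defines a $U^-$-invariant function of weight $\gamma$ on $Y^\circ$. If $f(y)\neq0$, this function is nonzero on $O_y$, since $V(\mu)$ is irreducible. Hence it is nonzero on $S_y$.

Conversely, let $h\in\C[S_y]$ be a nonzero $U_L^-$-invariant function of weight $\gamma$. By \eqref{eq-product}, it extends to a $U^-$-invariant function on $O_y\cap Y^\circ$. For large $n_\alpha$, the product $h\prod(v_\alpha^*)^{n_\alpha}$ is a lowest weight vector in the multihomogeneous coordinate ring of $O_y$. By complete reducibility it lifts to a lowest weight vector among the polynomials of the same multidegree. This gives a covariant of defect $\gamma$ which does not vanish at $y$.

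Thus $y$ is admissible if and only if the weights of $\C[S_y]^{U_L^-}$ lie in $K_w$. Every weight of $\C[S_y]$ is obtained from one of these by adding positive roots of $L$, which lie in $K_w$.
\end{proof}

\section{Construction of the representatives}\label{s-construction}

Fix an admissible point $y$, and let $E=\{g\in G\mid g^{-1}y\in\Sigma\}$. By Lemma \ref{lem-slice}, $E\times U_Q^-$ is isomorphic to the nonempty open set $\{g\mid g^{-1}y\in Y^\circ\}$ of $G$. Hence $E$ is irreducible. For every $u\in W$ with $\Phi_u\supset\Phi_w$, we put
\[
Z_u^\circ=EuB/B,\qquad Z_u=\overline{Z_u^\circ}.
\]
These sets are irreducible, and $Z_w=Z_y$.

\begin{lemma}\label{lem-cells}
Let $\Phi_u\supset\Phi_w$, and let $s$ be a simple reflection.
\begin{enumerate}
\item The dimension of $Z_u$ is $\ell(u)$.
\item If $us<u$, then $Z_u$ is a union of fibers of $\pi_s$.
\item If $us>u$, then $\pi_s$ is injective on $Z_u^\circ$.
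\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_u=U_Q^-\cap uUu^{-1}$. Its roots are the roots $-\delta$ of $U_Q^-$ with $\delta\in\Phi_u$. The remaining roots of $U_Q^-$ are exactly those of $-\Psi_u$, because $\Psi_u\subset\Psi_w$ contains no root of $L$. By \eqref{eq-product},
\[
C=u^{-1}U_uS_y
\]
is an irreducible locally closed subset of $O_y$ of codimension $|\Psi_u|$, and it meets $Gy$.

For a dominant one-parameter subgroup $\tau$ of $T$, let $F_\tau$ be the set of $z\in O_y$ such that each $z_\alpha$ involves only weights $\mu$ with $\langle\mu,\tau\rangle\geq\langle u^{-1}\omega_\alpha,\tau\rangle$. This set is closed, and it is stable under the parabolic subgroup defined by $\tau$. Choose $\tau_0$ regular dominant, and choose $\tau_s$ dominant and orthogonal to $\alpha_s$ but to no other simple root. We claim that
\begin{align}
F_\tau\cap u^{-1}Y^\circ&=C&&\text{if $\tau=\tau_0$, or $\tau=\tau_s$ and $us<u$};\label{eq-F}\\
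\lim_{t\to0}\tau(t)z&=u^{-1}v\quad(z\in C)&&\text{if $\tau=\tau_0$, or $\tau=\tau_s$ and $us>u$}.\label{eq-limit}
\end{align}

Indeed, $uF_\tau\cap Y^\circ$ is the set of points of the affine variety \eqref{eq-product} which have a limit in it under $u\tau(t)u^{-1}$ as $t\to0$. It is defined by the vanishing of all functions of weight $\gamma$ with $\langle u^{-1}\gamma,\tau\rangle>0$. By Lemma \ref{lem-weights}, the weights of $\C[S_y]$ lie in $K_w\subset K_u$, so this imposes no condition on the factor $S_y$. In the cases of \eqref{eq-F}, a positive root $\delta$ satisfies $\langle u^{-1}\delta,\tau\rangle>0$ exactly when $\delta\in\Psi_u$; for $\tau_s$ this uses $u\alpha_s<0$. So the condition on the factor $U_Q^-$ defines $U_u$, which proves \eqref{eq-F}.

In the cases of \eqref{eq-limit}, we have $\langle u^{-1}\delta,\tau\rangle<0$ for all $\delta\in\Phi_u$; for $\tau_s$ this uses $u\alpha_s>0$. The ideal of $v$ in $\C[U_uS_y]$ has its weights in $K_u\setminus\{0\}$, and \eqref{eq-limit} follows.

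(1) By \eqref{eq-F} and \eqref{eq-limit}, $C$ is the set of $z\in O_y$ with $\lim_{t\to0}\tau_0(t)z=u^{-1}v$. Hence it is $B$-stable. Since $u^{-1}U_uu\subset B$, we have
\[
Z_u^\circ=\{gB\mid g^{-1}y\in C\}.
\]
The map $G\to O_y$, $g\mapsto g^{-1}y$, is smooth. So $Z_u$ has codimension $|\Psi_u|$ in $G/B$, and $Z_u=\{gB\mid g^{-1}y\in\overline C\}$.

(2) By \eqref{eq-F}, $\overline C$ is an irreducible component of $F_{\tau_s}$. Hence it is stable under the connected group $P_s$.

(3) Suppose that $z$ and $pz$ lie in $C$, where $p\in P_s$. We must show that $p\in B$. Let $p_0=\lim_{t\to0}\tau_s(t)p\tau_s(t)^{-1}$ be the Levi component of $p$. By \eqref{eq-limit}, $p_0$ fixes $u^{-1}v$, that is, $p_0\in u^{-1}Qu$. Since $u\alpha_s\in\Psi_u$ is not a root of $L$, the group $u^{-1}Qu$ has $\alpha_s$ but not $-\alpha_s$ as a root. Hence $p_0\in B$, and so $p\in B$.
\end{proof}

\begin{proposition}\label{prop-construction}
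For every admissible $y$, the variety $Z_y$ is a representative of $[X(w)]$, and $c(Z_y)=y$.
\end{proposition}

\begin{proof}
We show by descending induction on $\ell(u)$ that $[Z_u]=[X(u)]$ whenever $\Phi_u\supset\Phi_w$. For $u=w_0$ this follows from Lemma \ref{lem-cells}(1). Let $u\neq w_0$, and let $s$ be a simple reflection. If $us<u$, then $\partial_s[Z_u]=0$ by Lemma \ref{lem-cells}(2).

If $us>u$, then $\Phi_{us}\supset\Phi_u$, and $Z_u^\circ$ and $Z_{us}^\circ$ have the same image $EuP_s/P_s$ under $\pi_s$. By Lemma \ref{lem-cells}(2) applied to $us$, we get
\begin{equation}\label{eq-sweep}
Z_{us}=\pi_s^{-1}\pi_s(Z_u).
\end{equation}
By Lemma \ref{lem-cells}(3) and induction, $\partial_s[Z_u]=[Z_{us}]=[X(us)]$. Thus $\partial_s[Z_u]=\partial_s[X(u)]$ for all $s$, and Lemma \ref{lem-divided}(1) completes the induction.

Now let $\alpha\in D$ and $u=s_\alpha w_0$. By \eqref{eq-sweep}, $(Z_y)^\alpha=Z_u$. For $gB\in Z_u$ we have $g^{-1}y\in F_{\tau_0}$, in the notation of the previous proof. Since $u^{-1}\omega_\alpha$ is not the lowest weight of $V_\alpha$, the vector $g^{-1}y_\alpha$ has no component of lowest weight. Hence $Z_u\subset H(y_\alpha)$, and these two irreducible divisors are equal.
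\end{proof}

\section{Deformations of Schubert varieties}\label{s-deformations}

In this section we assume the hypothesis of Theorem \ref{thm-main}.

\subsection{The weights of first order deformations}
Call $\eta\in\Phi_w$ a \emph{covering root} if $\ell(s_\eta w)=\ell(w)-1$.

\begin{lemma}\label{lem-roots}
\begin{enumerate}
\item Let $\eta\in\Phi_w$ and $\beta\in\Psi_w$. If $\beta+\eta\notin\Phi_w$, then $\beta+k\eta\notin\Phi_w$ for all $k\geq1$.
\item The Lie algebra $\fm$ is generated by the $e_\eta$ with $\eta$ a covering root.
\end{enumerate}
\end{lemma}

\begin{proof}
In the cominuscule case, let $\deg\delta\in\{-1,0,1\}$ be the coefficient of the marked simple root in $w^{-1}\delta$. Since $w$ is the longest element of its coset modulo the Weyl group of $P$, a positive root lies in $\Psi_w$ if its degree is $1$, and in $\Phi_w$ otherwise.

(1) Root strings are unbroken, so we may assume that $\beta+\eta\in\Psi_w$. In type $ADE$, $\beta+2\eta$ is then not a root. In the cominuscule case $\deg\eta=0$, so all roots $\beta+k\eta$ lie in $\Psi_w$.

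(2) It suffices to show that a root $\eta\in\Phi_w$ which is not covering is a sum of two roots of $\Phi_w$. Let $A=\{\delta\in\Phi^+\mid s_\eta\delta<0\}$. The reflection $s_\eta$ permutes $\Phi^+\setminus A$, and $\delta\mapsto\delta'=-s_\eta\delta$ is an involution of $A$ whose only fixed point is $\eta$. Counting inversions gives
\[
\ell(w)-\ell(s_\eta w)=2|A\cap\Phi_w|-|A|.
\]
For $\delta\in A\setminus\{\eta\}$ we have $\delta+\delta'=k\eta$ with $k=\langle\delta,\eta^\vee\rangle>0$. So at least one of $\delta,\delta'$ lies in $\Phi_w$. As $\eta$ is not covering, there is a pair with both members in $\Phi_w$.

If $k=1$, as is always the case in type $ADE$, we are done. Otherwise we are in the cominuscule case and $k=2$. Then $\zeta=\delta-\eta=\eta-\delta'$ is a root, which we may assume positive after exchanging $\delta$ and $\delta'$. The degrees of $\delta,\delta'$ lie in $\{-1,0\}$ and have even sum, so $\deg\zeta=0$. Hence $\zeta\in\Phi_w$ and $\eta=\delta'+\zeta$.
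\end{proof}

Let $\sN$ be the normal sheaf of $X(w)$ in $G/B$. The tangent space $T_o\sH$ is a $Q$-submodule of $H^0(X(w),\sN)$, and it contains the image $\fg\cdot o$ of $\fg$.

\begin{proposition}\label{prop-normal}
\begin{enumerate}
\item All weights of $H^0(X(w),\sN)/\fg\cdot o$ lie in $-K_w$.
\item Every nonzero $B$-submodule of $H^0(X(w),\sN)$ has a weight in $-\Psi_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=H^0(X(w),\sN)^*$. By means of the Killing form, the cotangent bundle of $G/B$ is a subbundle of the trivial bundle with fiber $\fg$. The conormal space of $X(w)$ at $x_w$ is $(\fb+\Ad(w)\fb)^\perp=\fn$. Evaluation at $x_w$ gives a $T$-equivariant map
\[
\varphi:\fn\to M,\qquad \varphi(e)(\nu)=\langle\nu(x_w),e\rangle .
\]
Its composite with the restriction map $M\to\fg^*\cong\fg$ is the inclusion of $\fn$. A section $\nu$ annihilated by $\sU(\fm)\varphi(\fn)$ vanishes on the open cell $\exp(\fm)x_w$. It is then zero, because $\sN$ is torsion free. Thus
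\begin{equation}\label{eq-generation}
M=\sU(\fm)\varphi(\fn).
\end{equation}
A $B$-submodule without weights in $-\Psi_w$ is annihilated by $\varphi(\fn)$, hence by $M$. This proves (2).

Let $\eta$ be a covering root, and consider the complete curve
\[
\Gamma=\exp(\fg_\eta)x_w\cup\{x_{s_\eta w}\}.
\]
It lies in the smooth locus of $X(w)$, since $X(w)$ is normal and the $B$-orbit of $x_{s_\eta w}$ has codimension one in it. The conormal spaces along $\Gamma$ therefore form a subbundle of $\Gamma\times\fg$. Its fiber at $\exp(te_\eta)x_w$ is $\exp(t\ad e_\eta)\fn$.

Let $\fn_0\subset\fn$ be spanned by the $e_\beta$ with $\beta\in\Psi_w$ and $\beta+\eta\notin\Phi_w$. By Lemma \ref{lem-roots}(1), $\fn_0$ is stable under $\ad e_\eta$. So it lies in all the above fibers, and by continuity also in the fiber at $x_{s_\eta w}$. For $e\in\fn_0$ and a global section $\nu$, the function $\langle\nu,e\rangle$ is then regular on $\Gamma$, hence constant. This says that
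\[
\exp(te_\eta)\,\varphi\big(\exp(-t\ad e_\eta)e\big)\in M
\]
does not depend on $t$. Differentiating, we obtain
\begin{equation}\label{eq-relation}
e_\eta\varphi(e_\beta)=\varphi([e_\eta,e_\beta])\qquad\text{if }\beta\in\Psi_w,\ \beta+\eta\notin\Phi_w .
\end{equation}

If instead $\beta+\eta\in\Phi_w$, then $e_\eta\varphi(e_\beta)\in M_K$. Also $e_\eta M_K\subset M_K$. By Lemma \ref{lem-roots}(2), the subspace $\varphi(\fn)+M_K$ is stable under $\fm$, and by \eqref{eq-generation} it equals $M$. The map $M\to\fg^*$ is injective on $\varphi(\fn)$, so its kernel has all its weights in $K_w$. This is the dual form of (1).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop-converse}
Let $Z\in\sH$ and $y=c(Z)$. Then $y$ is admissible and $Z=Z_y$.
\end{proposition}

\begin{proof}
Let $\sH'$ be the closure of the $G$-orbit of $Z$ in $\sH$. It contains $o$, and $c(\sH')=O_y$. Let $\sS\subset\sH'$ be the scheme-theoretic preimage of $\Sigma$. By Lemma \ref{lem-slice}, $U_Q^-\times\sS$ is isomorphic to an open subset of $\sH'$. Hence $\sS$ is an irreducible reduced $T$-variety, and
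\[
T_o\sH'=\fg\cdot o\oplus T_o\sS .
\]
By Proposition \ref{prop-normal}(1), the weights of $T_o^*\sS$ lie in $K_w$. A nonzero element of the local ring at $o$ has a nonzero leading term in a quotient of $\operatorname{Sym}T_o^*\sS$. Therefore
\begin{equation}\label{eq-local}
\text{every $T$-eigenvector in $\mathcal O_{\sS,o}$ has its weight in $K_w$.}
\end{equation}
As $c:\sS\to S_y$ is surjective, $\C[S_y]$ embeds in this local ring. By Lemma \ref{lem-weights}, $y$ is admissible.

Next we show that every $Z'\in\sS$ contains $x_w$. The opposite cell $\Omega=U^-x_w$ is an affine space with origin $x_w$, whose coordinates have the weights $\beta\in\Psi_w$. It has complementary dimension to $X(w)$ and meets it transversally at $x_w$. The universal family is smooth over $\sS$ at $(o,x_w)$. Hence the $T$-scheme
\[
\mathcal J=\{(Z',x)\in\sS\times\Omega\mid x\in Z'\}
\]
is \'etale over $\sS$ at $(o,x_w)$. Its cotangent space at this point is $T_o^*\sS$, so its local ring also has the property \eqref{eq-local}. By \eqref{eq-separation}, the coordinates of $\Omega$ vanish in this local ring. Thus $x_w\in Z'$ for all $Z'$ in a neighborhood of $o$, and so for all $Z'\in\sS$.

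If $g^{-1}y\in\Sigma$, then $g^{-1}Z\in\sS$, and so $gx_w\in Z$. Hence $Z_y\subset Z$. Both are irreducible of dimension $\ell(w)$ by Proposition \ref{prop-construction}, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Propositions \ref{prop-construction} and \ref{prop-converse}, the morphism $c$ is a bijection from $\sH$ onto the set of admissible points, with inverse $y\mapsto Z_y$. Since $\sH$ is projective, it remains to show that $c$ is unramified.

The kernel of $dc_o$ is a $B$-submodule of $H^0(X(w),\sN)$. It meets $\fg\cdot o$ trivially, because $o$ and $v$ have the same stabilizer. By Proposition \ref{prop-normal}(1), its weights lie in $-K_w$. By Proposition \ref{prop-normal}(2) and \eqref{eq-separation}, it is zero. The ramification locus of $c$ is closed, $G$-stable and does not contain $o$. Hence it is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-distribution}]
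Taking preimages, we may assume that $X=G/B$. Keep the notation of the proof of Proposition \ref{prop-converse}. The points $gx_w$ with $g^{-1}Z\in\sS$ are dense in $Z$. So it suffices to show that
\[
\dim(T_{x_w}Z'\cap\sD_{x_w})=\dim(\fm\cap\sD_{x_w})
\]
for all $Z'$ in a neighborhood of $o$ in $\sS$.

We have $T_{x_w}(G/B)=\fm\oplus\bigoplus_{\beta\in\Psi_w}\fg_{-\beta}$. For $Z'$ near $o$, the point $x_w$ is a smooth point of $Z'$, and $T_{x_w}Z'$ is the graph of a linear map $e_\eta\mapsto\sum_\beta a_{\beta\eta}(Z')e_{-\beta}$ on $\fm$. The function $a_{\beta\eta}$ has weight $\beta+\eta$. If it is nonzero, then $\beta+\eta\in K_w$ by \eqref{eq-local}. The negative roots $w^{-1}\eta$ and $-w^{-1}\beta$ then satisfy $w^{-1}\eta\leq-w^{-1}\beta$ in the root order. Since $w^{-1}\sD_{x_w}$ is a $B$-submodule of $\fg/\fb$, it follows that $e_\eta\in\sD_{x_w}$ implies $e_{-\beta}\in\sD_{x_w}$. As $\sD_{x_w}$ is a sum of root spaces, the projection to $\fm$ maps $T_{x_w}Z'\cap\sD_{x_w}$ isomorphically onto $\fm\cap\sD_{x_w}$.
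\end{proof}

\section{Equations and examples}\label{s-equations}

\subsection{The equations of the admissible locus}

\begin{proof}[Proof of Theorem \ref{thm-equations}]
The moment polytope of $O_y$ is the closure of the set of $\mu/k$ such that some covariant of multidegree $(k,\dots,k)$, with values in $V(\mu)$, does not vanish at $y$, see \cite{Bri87}. Taking the Cartan product of a covariant with $y_\alpha$ raises $n_\alpha$ by one, keeps the defect, and keeps the covariant nonzero at $y$. So (i) and (ii) are equivalent.

Let $q_{\beta,\delta}$ be the linear form on $Y^\circ$ appearing in (iii). It has weight $\beta+\delta$, so (i) implies (iii) by Lemma \ref{lem-weights}.

Assume (iii). As a $\fu$-module, $T_v^*Y$ is the direct sum of the hyperplanes $v_\alpha^\perp\subset V_\alpha^*$. The summand $v_\alpha^\perp$ is generated by $e_\alpha v_\alpha^*=-p_\alpha$, and we have $e_\delta\,p_\beta=-q_{\beta,\delta}$. Let $M=T_v^*O_y$, which is a quotient of $T_v^*Y$. Let $M_0\subset M$ be the span of the images of the $p_\beta$ with $\beta\in\Psi_w$. Since $D\subset\Psi_w$, we have $M=\sU(\fu)M_0$.

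The kernel of $M\to T_v^*S_y$ is spanned by the images of the $p_\varepsilon$, $\varepsilon\in\Phi^+$. Let $\beta\in\Psi_w$ and $\delta\in\Phi^+$ with $\beta+\delta\notin K_w$. By (iii), the image of $e_\delta p_\beta$ lies in this kernel. Its weight is not in $\Phi_w$, so it lies in $M_0$. By \eqref{eq-separation}, this applies to all $\delta\in\Psi_w$, and so $\fn M_0\subset M_0$. Therefore
\[
M=\sU(\fm)\sU(\fn)M_0=\sU(\fm)M_0 .
\]
For $\delta\in\Phi_w$, the same observation shows that $M_0+M_K$ is stable under $\fm$. Hence $M=M_0+M_K$, and all weights of $T_v^*S_y$ lie in $K_w$. Taking leading terms at $v$, we see that the same holds for $\C[S_y]$. By Lemma \ref{lem-weights}, $y$ is admissible.
\end{proof}

\begin{remark}
Compose the forms $q_{\beta,\delta}$ of (iii) with the projection $Y^\circ\to\Sigma$ of Lemma \ref{lem-slice}, and homogenize. This gives fewer than $|\Phi^+|^2+1$ polynomials whose $G$-translates cut out the admissible locus as a set.
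\end{remark}

\subsection{Two classes in adjoint varieties}\label{s-examples}
Let $N=T_vY/\fg\cdot v$ be the normal space to the closed orbit of $Y$. By Theorem \ref{thm-main} and Proposition \ref{prop-normal}(1),
\begin{equation}\label{eq-bound}
T_o\sH/\fg\cdot o\ \text{ is a $Q$-submodule of $N$ with weights in }-K_w .
\end{equation}
Below we say that a vector of weight $-\gamma$ in $T_vY$ or $N$ has \emph{depth} $\gamma$.

\begin{proof}[Proof of Corollary \ref{cor-examples}]
In both cases $s_2$ is the only simple reflection $s$ with $ws>w$. So $X(w)$ is the preimage of a Schubert variety $X_0$ in the adjoint variety, of dimension $9-4=5$ and $21-6=15$ respectively. We first find a subspace $N_0\subset N$ with the following properties.
\begin{enumerate}
\item[(a)] It has dimension $3$, respectively $2$, and its depths lie in $K_w$.
\item[(b)] A $Q$-submodule of $N$ not contained in $N_0$ has a depth in $\Psi_w$, and has four linearly independent depths.
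\end{enumerate}

\emph{The case $D_4$.} Here $D=\{\alpha_1,\alpha_3,\alpha_4\}$ and $\Psi_w=D\cup\{\beta\}$, where $\beta=\alpha_1+\alpha_2+\alpha_3+\alpha_4$. Let $i$ range over $\{1,3,4\}$. The depths of $N$ are $\beta-\alpha_i$ and $\beta+\alpha_2+\alpha_i$, with multiplicity one, and $\beta$ and $\beta+\alpha_2$, with multiplicity two. Let $N_0$ be the sum of the three spaces of depth $\beta-\alpha_i$. Then (a) holds.

The spaces of depth $\beta$ and $\beta+\alpha_2$ are both $\C^3$ modulo the diagonal, with one coordinate for each factor of $Y$. The copy of $\mathfrak{sl}_2$ in the Lie algebra of $L$ identifies them. The operator $e_{\alpha_i}$ maps the space of depth $\beta+\alpha_2+\alpha_i$ onto the $i$-th coordinate line. On the space of depth $\beta$, it is the difference of the other two coordinates. If three coordinates are not all equal, then at least two of their differences are nonzero. So a submodule not contained in $N_0$ has the depths $\beta$ and $\beta+\alpha_2$, and two of the depths $\beta-\alpha_i$. This proves (b).

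\emph{The case $E_6$.} Here $D=\{\alpha_1,\alpha_6\}$ and
\[
\Psi_w=\{\alpha_1,\ \alpha_6,\ \alpha_1+\alpha_3,\ \alpha_5+\alpha_6,\ \beta,\ \beta+\alpha_2\},
\]
where $\beta=\alpha_1+\alpha_3+\alpha_4+\alpha_5+\alpha_6$. We grade by the coefficients of $\alpha_1$ and $\alpha_6$ in the depth. Under $L$, which is of type $D_4$, the space $V_{\alpha_1}/\C v_{\alpha_1}$ has irreducible summands of dimension $8$ in the degrees $(1,0)$, $(1,1)$, $(2,1)$, and of dimension $1$ in the degrees $(2,0)$, $(2,2)$. The same holds for $V_{\alpha_6}$ with the two degrees exchanged. The subspace $\fg\cdot v$ consists of the summands of degrees $(1,0)$ and $(0,1)$ and of a diagonal in degree $(1,1)$.

Let $N_0$ be the part of $N$ of degrees $(2,0)$ and $(0,2)$. The depth in degree $(2,0)$ is
\[
(\alpha_1+\alpha_3+\alpha_4+\alpha_2)+(\alpha_1+\alpha_3+\alpha_4+\alpha_5)\in K_w ,
\]
and the other one is symmetric. So (a) holds. Within $V_{\alpha_1}$, raising operators lead from degree $(2,2)$ to $(2,1)$, and from $(2,1)$ to $(1,1)$. The same holds symmetrically in $V_{\alpha_6}$. So a submodule not contained in $N_0$ contains the $8$-dimensional part of $N$ of degree $(1,1)$. This part has $\beta$ as a depth, and (b) follows.

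\emph{Conclusion.} Each $V_\alpha$ with $\alpha\in D$ contains a unique $H$-fixed line. These lines form a point $y\in Y$ whose stabilizer has identity component $H$. Thus $O_y$ has dimension $14$, respectively $26$, while $G/Q$ has dimension $11$, respectively $24$. Hence $\dim S_y=\dim N_0\leq3$. The weights of $\C[S_y]$ span a lattice of rank at most $\dim S_y$. By (b), the $Q$-submodule $T_vO_y/\fg\cdot v\cong T_vS_y$ lies in $N_0$. By (a) and Lemma \ref{lem-weights}, $y$ is admissible, so that $O_y\subset c(\sH)$.

On the other hand, \eqref{eq-bound} and (b) give
\[
\dim T_o\sH\leq\dim G/Q+\dim N_0=\dim O_y .
\]
So $\sH$ is smooth at $o$, of dimension $\dim O_y$. Every irreducible component of $\sH$ contains $o$, and so would the singular locus if it were nonempty. Hence $\sH$ is smooth and $c(\sH)=O_y$.

Finally, $Z_y\subset X$ is $H$-stable, of dimension $5$, respectively $15$. The group $H$ fixes no line in $\fg$, and hence no point of $X\subset\PP(\fg)$. Its nontrivial flag varieties have dimension at least $5$, respectively $15$. So $Z_y$ is a closed $H$-orbit. Since $\sH\neq G\cdot o$, the variety $X_0$ is singular by Theorem \ref{thm-known}.
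\end{proof}

\begin{thebibliography}{BCF08}

\bibitem[BH61]{BH61} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961), 461--513.

\bibitem[BCF08]{BCF08} P. Bravi and S. Cupit-Foutou, \emph{Equivariant deformations of the affine multicone over a flag variety}, Adv. Math. 217 (2008), 2800--2821.

\bibitem[Bri87]{Bri87} M. Brion, \emph{Sur l'image de l'application moment}, Lecture Notes in Math. 1296, Springer, 1987, 177--192.

\bibitem[Bri01]{Bri01} M. Brion, \emph{On orbit closures of spherical subgroups in flag varieties}, Comment. Math. Helv. 76 (2001), 263--299.

\bibitem[Bri03]{Bri03} M. Brion, \emph{Multiplicity-free subvarieties of flag varieties}, Contemp. Math. 331 (2003), 13--23; arXiv:math/0211028.

\bibitem[BL87]{BL87} M. Brion and D. Luna, \emph{Sur la structure locale des vari\'et\'es sph\'eriques}, Bull. Soc. Math. France 115 (1987), 211--226.

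\bibitem[BLV86]{BLV86} M. Brion, D. Luna and Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986), 617--632.

\bibitem[Bry00]{Bry00} R. Bryant, \emph{Rigidity and quasi-rigidity of extremal cycles in Hermitian symmetric spaces}, arXiv:math/0006186.

\bibitem[Cos11]{Cos11} I. Coskun, \emph{Rigid and non-smoothable Schubert classes}, J. Differential Geom. 87 (2011), 493--514.

\bibitem[Cos14]{Cos14} I. Coskun, \emph{Rigidity of Schubert classes in orthogonal Grassmannians}, Israel J. Math. 200 (2014), 85--126.

\bibitem[CR13]{CR13} I. Coskun and C. Robles, \emph{Flexibility of Schubert classes}, Differential Geom. Appl. 31 (2013), 759--774.

\bibitem[DL26]{DL26} C. Ding and Q. Li, \emph{Homological rigidity and Schur rigidity of Schubert varieties in rational homogeneous spaces}, arXiv:2607.18593.

\bibitem[HM13]{HM13} J. Hong and N. Mok, \emph{Characterization of smooth Schubert varieties in rational homogeneous manifolds of Picard number 1}, J. Algebraic Geom. 22 (2013), 333--362.

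\bibitem[LSY24]{LSY24} Y. Liu, A. Sheshmani and S.-T. Yau, \emph{Rigid Schubert classes in partial flag varieties}, arXiv:2401.11375.

\bibitem[Res17]{Res17} N. Ressayre, \emph{Distributions on homogeneous spaces and applications}, arXiv:1709.09406.

\bibitem[RT12]{RT12} C. Robles and D. The, \emph{Rigid Schubert varieties in compact Hermitian symmetric spaces}, Selecta Math. (N.S.) 18 (2012), 717--777.

\end{thebibliography}

\end{document}
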